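# Covering sets by Lipschitz graphs: the sharp theorem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $d+1$ directions in general position in $\mathbb R^d$. We prove that any $N$ points can be covered by $CN^{1/d}$ Lipschitz graphs in these directions, with a Lipschitz constant independent of $N$. Likewise, any set of measure less than $m$ can be covered by Lipschitz slabs of total width $Cm^{1/d}$. For $d\ge3$, both statements fail for the $d$ coordinate directions, whatever the Lipschitz constant. We also find the critical Lipschitz constant for covering Lebesgue null sets. The main tool is a Loomis–Whitney inequality for Lipschitz curves which has no loss.

## 1. Introduction

Let $d\ge2$. For a unit vector $e$ write $z_e=z\cdot e$ and $z^\perp=z-z_ee$. If $f:e^\perp\to\mathbb R$ is $L$-Lipschitz, we call
$$\{z_e=f(z^\perp)\}\qquad\text{and}\qquad\{|z_e-f(z^\perp)|<w\}$$
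an *$L$-graph* and an *$L$-slab of width $w$* in direction $e$. Lebesgue outer measure is denoted by $|E|$.

### Previous results

By the Erdős–Szekeres–Dilworth argument, any $N$ points in the plane lie on $O(\sqrt N)$ 1-graphs in the two coordinate directions. Alberti, Csörnyei and Preiss [1, 2] deduced that planar null sets can be covered by slabs of arbitrarily small total width, and built their structure theory of null sets on this fact. Matoušek [13] and Alberti–Csörnyei–Preiss [1] asked for higher-dimensional versions. The following is known for $d\ge3$.

* Szabó and Tardos [15] showed that the most direct analogue of the Erdős–Szekeres lemma fails. This left open what happens with a large Lipschitz constant.
* Marchese [12], using [3, 6], covered *almost every point of a given singular measure* by slabs of small total width.
* Csörnyei and Jones announced a structure theorem for null *sets* in 2011 [11]. To my knowledge, no proof has appeared.
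* Guth [10] proved a multilinear Kakeya inequality for Lipschitz curves, with the loss of a small power of the ratio of scales.
* Gáspár [8] recently solved Laczkovich's mapping problem, and obtained the bound $C|E|^{1/d}$ for coverings by "generalized strips". These are defined by proximal maps of convex functions, and need not be slabs around graphs.

### Results

Unit vectors $e_0,\dots,e_d$ are *in general position* if any $d$ of them are linearly independent.

**Theorem 1.** *Let $e_0,\dots,e_d$ be in general position. There are $L,C<\infty$ such that:*

*(a) every set of $N$ points in $\mathbb R^d$ is covered by at most $CN^{1/d}$ $L$-graphs in these directions;*

*(b) every $E\subset\mathbb R^d$ with $|E|<m$ is covered by countably many $L$-slabs in these directions, of total width at most $Cm^{1/d}$.*

In particular, one $L$-graph contains at least $N^{1-1/d}/C$ of the points. Grids and cubes show that the exponents are optimal. The extra direction cannot be dropped.

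**Theorem 2.** *Let $d\ge3$ and $0<L<\infty$. There are $\tau>0$ and arbitrarily large finite sets $S\subset\mathbb R^d$ such that every $L$-graph in a coordinate direction contains at most $(\#S)^{1-1/d-\tau}$ points of $S$. Theorem 1(b) also fails for the coordinate directions, for every $C$.*

An *$(\varepsilon,e)$-chain* is a finite set in which any two points satisfy $|(z-\tilde z)^\perp|\le\varepsilon|(z-\tilde z)_e|$. Theorem 1 follows from the next inequality, in which $H$ is Shannon entropy.

**Theorem 3.** *Let $e_0,\dots,e_d$ be in general position. There is $\varepsilon>0$ with the following property. Suppose that the random variable $(X,\Gamma_0,\dots,\Gamma_d)$ takes finitely many values, and that $\Gamma_j$ is always an $(\varepsilon,e_j)$-chain containing $X$. Then*
$$\frac d{d+1}\sum_{j=0}^dH(X\mid\Gamma_j)\le H(X).$$

If the sharp exponent is not required, the Lipschitz constant can be optimized.

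**Theorem 4.** *Let $e_1,\dots,e_M$ be unit vectors. Suppose that every hyperplane is an $L'$-graph, for some $L'<L$, in one of these directions. Then there are $C,\alpha>0$ such that every $E\subset(0,1)^d$ with $|E|<m$ is covered by $L$-slabs in these directions of total width at most $Cm^\alpha$. Hence every Lebesgue null set in $\mathbb R^d$ is covered by such slabs of arbitrarily small total width.*

*The last conclusion fails if some hyperplane is not an $L$-graph in any of the directions.*

For the coordinate directions, every $L>\sqrt{d-1}$ therefore works and no $L<\sqrt{d-1}$ does. I claim no priority for the qualitative covering of null sets, which belongs to the announcement [11]. I also recall reports of unpublished examples of Csörnyei and Jones showing that Lipschitz multilinear Kakeya estimates must have some loss. Theorem 2 may be related to them.

### Method

We write $H(X)$ as an integral, over all scales, of the trace of the covariance $K$ of $X$ given a noisy observation. A direct comparison proves Theorem 3 with an error $\varepsilon^2H(X)$, which would spoil the exponent.

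We reduce the error to $C\varepsilon\Lambda$, where $\Lambda$ gives no weight to places and scales at which the law of $X$ looks like Lebesgue measure. We also find a gain whenever some $e_j$ is not an eigenvector of $K$. With $d+1$ directions, this gain controls the whole traceless part of $K$. Proposition 7 shows that the traceless part in turn controls $\Lambda$, so the gain absorbs the error.

Heat flow and entropy are established tools for Brascamp–Lieb and Kakeya inequalities [4, 5]. Formula (4) below is from [9], and the calculus of Section 2 is a deterministic form of Eldan's stochastic localization [7]. The use of chains and antichains follows [1, 12]. All the analytic statements we need are proved here.

## 2. Heat flow

Let $(X,\Gamma)$ take finitely many values, with $X\in\mathbb R^d$. Let $Z$ be an independent standard Gaussian vector. For $t>0$, the vector $Y=X-\sqrt t\,Z$ has density
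$$\rho(x,t)=\sum_z\mathbb P(X=z)\gamma_t(x-z),\qquad \gamma_t(x)=(2\pi t)^{-d/2}e^{-|x|^2/2t}.$$
Write $\langle\cdot\rangle$ for conditional expectation given $Y=x$. Under this conditioning, $Z=(X-x)/\sqrt t$. Put $D=\sqrt t\,\nabla_x$ and
$$y=D\log\rho=\langle Z\rangle,\qquad K=I+Dy=\langle Z\otimes Z\rangle-y\otimes y.$$
Thus $K\ge0$, and the tensor $DK=D^3\log\rho$ is fully symmetric. Let $K^\circ=K-\frac1d(\operatorname{tr}K)I$. Norms of tensors are Euclidean.

The same objects for the law of $X$ given $\Gamma$ are denoted by $\rho',y',K'$. They depend on $(x,t,\Gamma)$. For $f=f(x,t)$ set
$$\mathbb Ef=\int f\rho\,dx,\qquad [\![f]\!]=\int_0^\infty\mathbb Ef\,\frac{dt}t.$$

For a positive solution $h$ of the heat equation $\partial_th=\frac12\Delta h$, define
$$\mathcal L_hf=\frac th\Big(\frac12\Delta-\partial_t\Big)(hf)=-t\partial_tf+\tfrac12D\cdot Df+D\log h\cdot Df.$$
Write $\mathcal L=\mathcal L_\rho$ and $\mathcal L'=\mathcal L_{\rho'}$. We have
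$$\mathcal L_h(fg)=f\mathcal L_hg+g\mathcal L_hf+Df\cdot Dg,$$
and $\mathcal L_h(k/h)=0$ for every solution $k$ of the heat equation.

For $f=f(x,t,\Gamma)$ we have $\rho\langle f\rangle=\sum_\Gamma\mathbb P(\Gamma)\rho'f$, and therefore
$$\mathcal L\langle f\rangle=\langle\mathcal L'f\rangle.\tag{1}$$
Conditioning on $X$ in place of $\Gamma$ gives $\mathcal L\langle\Phi(Z)\rangle=\frac12\langle\Delta\Phi(Z)-Z\cdot\nabla\Phi(Z)\rangle$ for polynomials $\Phi$. With the product rule, this yields
$$\mathcal Ly=-\tfrac12y,\qquad\mathcal L|y|^2=|K-I|^2-|y|^2,\qquad\mathcal LK=K-K^2.\tag{2}$$

All functions that we integrate against $\rho$ or $\rho'$ grow at most polynomially in $x$, together with their derivatives, locally uniformly in $t$. Integration by parts gives
$$\mathbb E\mathcal Lf=-t\frac d{dt}\mathbb Ef,\qquad[\![\chi\mathcal Lf]\!]=[\![f\mathcal L^*\chi]\!],\qquad \mathcal L^*=t\partial_t+\tfrac12D\cdot D,\tag{3}$$
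for $\chi\in C_c^\infty(\mathbb R^d\times(0,\infty))$.

The probabilities $\pi_z=\mathbb P(X=z\mid Y=x)$ satisfy $\mathcal L\pi_z=0$ and $D\pi_z=\pi_z\big((z-x)/\sqrt t-y\big)$. Hence
$$\mathcal L\sum_z\pi_z\log\pi_z=\frac12\sum_z\frac{|D\pi_z|^2}{\pi_z}=\frac12\operatorname{tr}K.$$
The entropy $H(X\mid Y)$ tends to $0$ as $t\to0$ and to $H(X)$ as $t\to\infty$. So (3) gives
$$2H(X)=[\![\operatorname{tr}K]\!],\qquad 2H(X\mid\Gamma)=[\![\langle\operatorname{tr}K'\rangle]\!].\tag{4}$$

Whenever we divide by $\operatorname{tr}K$, we assume that $X$ is not constant, so that $\operatorname{tr}K>0$ everywhere.

## 3. One family of chains

In this section $\Gamma$ is an $(\varepsilon,e)$-chain containing $X$. We estimate
$$\ell=\langle\operatorname{tr}K'\rangle-K_{ee},\qquad\text{where }K_{ee}=Ke\cdot e,$$
in two ways.

**Lemma 5.** *We have*
$$\ell\le-\frac{|(Ke)^\perp|^2}{2\operatorname{tr}K}+2\varepsilon^2\operatorname{tr}K.$$

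*Proof.* The matrix $K'$ is an average of matrices $(z-\tilde z)\otimes(z-\tilde z)/2t$ with $z,\tilde z\in\Gamma$. Thus $\operatorname{tr}K'\le(1+\varepsilon^2)K'_{ee}$ and $|(K'e)^\perp|\le\varepsilon K'_{ee}$.

By the law of total covariance, $Q=K-\langle K'\rangle$ satisfies $0\le Q\le K$. Therefore
$$\ell\le\varepsilon^2\operatorname{tr}K-Q_{ee},\qquad|(Ke)^\perp|\le\varepsilon\operatorname{tr}K+(Q_{ee}\operatorname{tr}K)^{1/2}.$$
Square the second inequality and combine it with the first. ∎

For the second estimate, interpolate each value of $\Gamma$ by a curve $\sigma(s)=se+g(s)$, where $g:\mathbb R\to e^\perp$ is $\varepsilon$-Lipschitz. Define $a,b,r$, which depend on $(x,t,\Gamma)$, by
$$a=\int\gamma_t(x-\sigma(s))\,ds,\qquad ab=\int\gamma_t(x-\sigma(s))\,\dot g(s)\,ds,\qquad r=D\log\frac{\rho'}a.$$
Then $b\perp e$ and $|b|\le\varepsilon$. Both $a$ and $ab$ solve the heat equation, and
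$$\operatorname{div}\big(a(e+b)\big)=-\int\frac d{ds}\gamma_t(x-\sigma(s))\,ds=0.$$
Put
$$\bar b=\langle b\rangle,\qquad\beta=|\bar b|^2+\langle|b|^2\rangle,\qquad\varphi=\big\langle2\log\big((2\pi t)^{(d-1)/2}a\big)+|Z^\perp|^2\big\rangle.$$

**Lemma 6.** *For every $\varepsilon>0$,*
$$(e+\bar b)\cdot y+D\cdot\bar b=\langle(e+b)\cdot r\rangle,\tag{5}$$
$$|D\bar b|^2\le4\varepsilon^2\langle|r|^2\rangle+\mathcal L\beta,\tag{6}$$
$$\ell=y_e^2-\langle|r|^2\rangle-\mathcal L\varphi.\tag{7}$$
*Moreover, $0\le\beta\le2\varepsilon^2$ and $|\varphi|\le C_\varepsilon(1+\langle|Z|^2\rangle)$. For $\varepsilon\le1/10$ one can take $C_\varepsilon=C\varepsilon$.*

*Proof.* To get (5), take the divergence of
$$\rho(e+\bar b)=\sum_\Gamma\mathbb P(\Gamma)\,\frac{\rho'}a\,a(e+b).$$

Since $\mathcal L'=\mathcal L_a+r\cdot D$ and $\mathcal L_ab=0$, we have $\mathcal L'b=(r\cdot D)b$. By (1),
$$\mathcal L\beta=|D\bar b|^2+\big\langle|Db|^2+2(b+\bar b)\cdot(r\cdot D)b\big\rangle\ge|D\bar b|^2-4\varepsilon^2\langle|r|^2\rangle.$$
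This is (6).

Next, $2\mathcal L'\log a=|D\log a|^2+2r\cdot D\log a=|y'|^2-|r|^2$. Also $\mathcal L\log t=-1$ and $\mathcal L\langle|Z^\perp|^2\rangle=d-1-\langle|Z^\perp|^2\rangle$. Using $\langle|Z|^2\rangle=\langle|y'|^2+\operatorname{tr}K'\rangle$, we obtain
$$\mathcal L\varphi=\langle|y'|^2-|r|^2-|Z^\perp|^2\rangle=\langle Z_e^2\rangle-\langle\operatorname{tr}K'\rangle-\langle|r|^2\rangle.\tag{8}$$
Since $\langle Z_e^2\rangle=y_e^2+K_{ee}$, this is (7).

The bound on $\beta$ is clear. To bound $\varphi$, let $G$ be a scalar standard Gaussian. Because $X$ lies on $\sigma$, the substitution $s=x_e+\sqrt t\,G$ gives
$$(2\pi t)^{(d-1)/2}a=\mathbb E_G\exp\big(-\tfrac12|Z^\perp+h(G)|^2\big),\qquad|h(G)|\le\varepsilon|G-Z_e|.$$
This quantity is at most $1$, and Jensen's inequality bounds its logarithm below by $-C_\varepsilon(1+|Z|^2)$. For $\varepsilon\le1/10$ we have
$$\big||Z^\perp+h(G)|^2-|Z^\perp|^2\big|\le5\varepsilon(G^2+|Z|^2),$$
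and integrating in $G$ gives the sharper bound. ∎

## 4. The traceless part of the covariance controls non-flatness

This section concerns only the law of $X$. Constants depend only on $d$ and on their subscripts. Define
$$\mathcal A=\Big[\!\!\Big[\frac{|K^\circ|^2}{\operatorname{tr}K}\Big]\!\!\Big],$$
which is finite by (4).

**Proposition 7.** *There are a function $\zeta\in C_c^\infty(\mathbb R^d\times(0,\infty))$ with $0\le\zeta\le1$ and a compact set $F$ such that:*

*(i) on $F$, $\zeta=1$ and all derivatives of $\zeta$ vanish;*

*(ii) on $\operatorname{supp}\zeta$, we have $\operatorname{tr}K\ge1$ and $\langle|Z|^2\rangle+|DK|+|D\zeta|+|\mathcal L^*(\zeta^2)|\le C$;*

*(iii) the quantity*
$$\Lambda=[\![\,1_{F^c}\operatorname{tr}K+1_F(|y|^2+|K-I|^2+|DK|^2)\,]\!]$$
*satisfies $\Lambda\le C\mathcal A$.*

*Proof.* We use a parameter $R\ge2$, chosen at the end. Until then, constants do not depend on $R$.

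**Step 1: a tail estimate.** We claim that for every integer $n\ge2$,
$$[\![1_{|y|>R}\operatorname{tr}K]\!]\le C_n\big(R^{-n}[\![1_{|y|>1}\operatorname{tr}K]\!]+\mathcal A\big).\tag{9}$$

The matrix $J=(\operatorname{tr}K)I-K$ is nonnegative. It is divergence free, because $DK$ is symmetric. If $K$ has eigenvalues $\lambda_i$, then $KJ$ has eigenvalues $\lambda_i\sum_{k\ne i}\lambda_k$. Consequently
$$0\le KJ\le\tfrac12\operatorname{tr}(KJ)\,I.\tag{10}$$

Write $s=|y|$ and $\hat y=y/s$, and define
$$\omega(s)=\frac{(s-1)_+^n}{1+R^{-n}(s-1)_+^n},\qquad V(y)=\frac{\omega(s)}{s^2}\,y.$$
The Jacobian matrix of $V$ is
$$\nabla V=\frac\omega{s^2}(I-2\hat y\otimes\hat y)+\frac{\omega'}s\,\hat y\otimes\hat y.$$
Since $\omega'\ge0$, (10) gives $\operatorname{tr}(\nabla V\,KJ)\ge0$. Expanding $\int D\cdot(\rho JV(y))\,dx=0$ and using $Dy=K-I$, we get
$$\mathbb E[\omega\,J\hat y\cdot\hat y]=\mathbb E\operatorname{tr}\big(\nabla V(I-K)J\big)\le\mathbb E\Big[\Big(\frac{d\,\omega}{s^2}+\frac{\omega'}s\Big)\operatorname{tr}K\Big].$$

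On the left,
$$J\hat y\cdot\hat y\ge\tfrac12\operatorname{tr}K-|K^\circ|\ge\tfrac14\operatorname{tr}K-\frac{|K^\circ|^2}{\operatorname{tr}K}.$$
On the right, the bounds $\omega\le(s-1)^n$ and $\omega'\le n\omega/(s-1)$ for $s>1$ show that the coefficient of $\operatorname{tr}K$ is at most $\omega/8+C_n1_{s>1}$. As $\omega\le R^n$, it follows that
$$\tfrac18[\![\omega\operatorname{tr}K]\!]\le C_n[\![1_{s>1}\operatorname{tr}K]\!]+R^n\mathcal A.$$
Finally, $\omega\ge c_nR^n$ for $s\ge R$. This proves (9).

**Step 2: an averaged bad set.** Fix a smooth probability density $\kappa(\xi,\theta)$ supported in $\{|\xi|\le1\}\times[2,3]$. Let $U=\{|y|>R\}$ and
$$p(x,t)=\iint\kappa(\xi,\theta)\,1_U(x+\sqrt t\,\xi,\theta t)\,d\xi\,d\theta.$$
Changing variables and differentiating the kernel shows that $p$ is smooth, with $|Dp|+|D^2p|+|t\partial_tp|\le C$. We claim that
$$B:=[\![1_{p>1/4}\operatorname{tr}K]\!]\le C[\![1_U\operatorname{tr}K]\!],\tag{11}$$
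$$\langle|Z|^k\rangle\le C_kR^k\quad\text{on }\{p\le1/2\},\quad\text{for all }k\ge1.\tag{12}$$

For (11), note that
$$t\rho\operatorname{tr}K=\min_{c\in\mathbb R^d}\sum_z\mathbb P(X=z)\gamma_t(x-z)|z-c|^2.$$
The semigroup property therefore gives
$$(\rho\operatorname{tr}K)(\cdot,t)*\gamma_{(\theta-1)t}\le\theta\,(\rho\operatorname{tr}K)(\cdot,\theta t).$$
Also $t^{-d/2}\kappa(\cdot/\sqrt t,\theta)\le C\gamma_{(\theta-1)t}$. By Fubini's theorem, $B\le4[\![p\operatorname{tr}K]\!]\le C[\![1_U\operatorname{tr}K]\!]$.

For (12), suppose that $p(x,t)\le1/2$. For some $\theta\in[2,3]$, the set
$$\Omega=\{\tilde x:|\tilde x-x|\le\sqrt t,\ |y(\tilde x,\theta t)|\le R\}$$
has measure at least $ct^{d/2}$. The function $y_i(\tilde x,\theta t)+(\tilde x_i-x_i)/\sqrt{\theta t}$ is nondecreasing in $\tilde x_i$, with derivative $K_{ii}/\sqrt{\theta t}$. On $\Omega$ its absolute value is at most $R+1$. Integrating along coordinate lines gives
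$$\int_\Omega\operatorname{tr}K(\tilde x,\theta t)\,d\tilde x\le CRt^{d/2}.$$

So there is $\tilde x=x+\sqrt t\,\xi\in\Omega$ with $|y|^2+\operatorname{tr}K\le CR^2$ at $(\tilde x,\theta t)$. Let $\nu$ be the conditional law of $X$ at that point, and keep the notation $Z=(X-x)/\sqrt t$. Chebyshev's inequality gives $\nu(|Z|\le CR)\ge1/2$.

The conditional law at $(x,t)$ is proportional to $W\nu$, where
$$W=\exp\Big(-\frac{|Z|^2}2+\frac{|Z-\xi|^2}{2\theta}\Big),\qquad e^{-|Z|^2/2}\le W\le Ce^{-|Z|^2/8}.$$
Thus $\langle e^{|Z|^2/8}\rangle\le e^{CR^2}$ at $(x,t)$, which implies (12).

**Step 3: the cutoffs.** Fix a smooth $\eta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. Set
$$\chi=\eta(p),\qquad\zeta=\chi\,\eta(|K-I|),\qquad F=\{p\le1/4,\ |K-I|\le1/4\}.$$
Then (i) holds, and $1\le\operatorname{tr}K\le2d$ on $\operatorname{supp}\zeta$.

By (12), $\chi$ has compact support in $x$, locally uniformly in $t$. For large $t$ we have $\operatorname{tr}K<1$ everywhere. If $\delta$ is the least distance between two values of $X$, then (12) gives
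$$\operatorname{tr}K\le Ct\delta^{-2}\langle|Z|^4\rangle\le CR^4t\delta^{-2}\quad\text{on }\operatorname{supp}\chi,$$
which is less than $1$ for small $t$. Hence $\zeta$ has compact support, $F$ is compact, and $\Lambda<\infty$.

The entries of $DK$, $D^2K$ and $t\partial_tK$ are universal polynomials in the conditional moments of $Z$. By (12), the upper bound in (ii) therefore holds with $CR^{n_1}$ in place of $C$, for a fixed exponent $n_1$.

**Step 4: control of $K-I$ and $DK$.** Symmetry of $DK$ gives
$$\sum_kD_kK^\circ_{ik}=(1-1/d)\,D_i\operatorname{tr}K.$$
So we can fix $A=A(d)$ with $A|DK^\circ|^2\ge\frac32|DK|^2$. Let
$$f=\operatorname{tr}K-\tfrac12|K|^2+A|K^\circ|^2.$$
By (2),
$$\mathcal Lf=\operatorname{tr}\big(K(I-K)^2\big)-\tfrac12|DK|^2+A|DK^\circ|^2+2A\operatorname{tr}\big(K^\circ(K-K^2)\big).$$
Splitting $K$ into its scalar and traceless parts shows that the last term has absolute value at most $C(1+\operatorname{tr}K)|K^\circ|^2$.

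If $\lambda_1$ is the largest eigenvalue of $K$, then
$$\operatorname{tr}\big(K(I-K)^2\big)\ge\tfrac1d(1-\lambda_1)^2\operatorname{tr}K,\qquad|K-I|^2\le C(1-\lambda_1)^2+C|K^\circ|^2.$$
On $\operatorname{supp}\chi$ we have $\operatorname{tr}K\le CR^2$, and hence
$$|K-I|^2\operatorname{tr}K+|DK|^2\le C\mathcal Lf+CR^4\frac{|K^\circ|^2}{\operatorname{tr}K},\qquad|f|\le CR^2\operatorname{tr}K.$$

Multiply by $\chi$ and integrate by parts as in (3), over a compact interval of times. The boundary terms are at most $CR^2\,\mathbb E\operatorname{tr}K$. By (4), they tend to zero along suitable sequences $t\to0$ and $t\to\infty$. Since $|\mathcal L^*\chi|\le C1_{p>1/4}$, we obtain
$$[\![\chi(|K-I|^2\operatorname{tr}K+|DK|^2)]\!]\le CR^4(\mathcal A+B).$$
At each point of $F^c$, either $p>1/4$, or $\chi=1$ and $|K-I|>1/4$. Therefore
$$\Lambda_0:=[\![1_{F^c}\operatorname{tr}K+1_F(|K-I|^2+|DK|^2)]\!]\le CR^4(\mathcal A+B).\tag{13}$$

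**Step 5: conclusion.** By (2) and (3),
$$[\![\zeta^2|y|^2]\!]=[\![\zeta^2|K-I|^2]\!]-[\![|y|^2\mathcal L^*(\zeta^2)]\!]\le CR^{n_1+2}\Lambda_0.$$
Here we used that $\mathcal L^*(\zeta^2)=0$ on $F$ and that $\operatorname{tr}K\ge1$ on $\operatorname{supp}\zeta$. With (13), this gives $\Lambda\le CR^{n_1+6}(\mathcal A+B)$.

The definition of $\Lambda$ also gives $[\![1_{|y|>1}\operatorname{tr}K]\!]\le2d\Lambda$. Apply (11), and then (9) with $n=n_1+7$, to get
$$\Lambda\le CR^{n_1+6}\mathcal A+CR^{-1}\Lambda.$$
Choose $R=R(d)$ so large that the last term is at most $\Lambda/2$. This proves (ii) and (iii). ∎

## 5. Proof of Theorem 3

There is a relation $\sum c_je_j=0$ with all $c_j\ne0$. So a linear isomorphism takes the vectors $c_je_j$ to the vertices of a regular simplex inscribed in the unit sphere. It takes sufficiently narrow cones into arbitrarily narrow cones, and it does not change the entropies. We may therefore assume that the $e_j$ are these vertices. We may also assume that $X$ is not constant.

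We then have
$$\frac d{d+1}\sum_je_j\otimes e_j=I,\qquad|K^\circ|^2\le C\sum_j|Ke_j-(Ke_j\cdot e_j)e_j|^2.\tag{14}$$
For the second statement, note that the $e_j$ span $\mathbb R^d$ and no two are orthogonal. A symmetric matrix having all of them as eigenvectors is therefore scalar. The inequality follows from the equivalence of norms on traceless symmetric matrices.

Let $\ell_j$ be the function $\ell$ of Section 3 for $(e_j,\Gamma_j)$. By (4) and (14), it suffices to prove that $\sum_j[\![\ell_j]\!]\le0$. Take $\zeta,F,\Lambda$ from Proposition 7; they do not depend on $j$. Fix $j$, omit it from the notation, and put
$$v=(Ke)^\perp,\qquad q=r-y_ee,\qquad\mathcal G=\Big[\!\!\Big[(1-\zeta^2)\frac{|v|^2}{\operatorname{tr}K}+\zeta^2\langle|q|^2\rangle\Big]\!\!\Big]<\infty.$$

**The error is at most $C\varepsilon\Lambda$.** By (7) and (5),
$$\begin{aligned}\ell&=-\langle|q|^2\rangle+2y_e(y_e-\langle r_e\rangle)-\mathcal L\varphi\\&=-\langle|q|^2\rangle+2y_e\big(\langle b\cdot r\rangle-\bar b\cdot y-D\cdot\bar b\big)-\mathcal L\varphi.\end{aligned}$$
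Use $2|y||D\cdot\bar b|\le C\varepsilon|y|^2+\varepsilon^{-1}|D\bar b|^2$, then (6), and then $|r|^2\le2|q|^2+2|y|^2$. For small $\varepsilon$ this gives
$$\ell\le-\tfrac12\langle|q|^2\rangle+C\varepsilon|y|^2+\mathcal L\psi,\qquad\psi=\beta/\varepsilon-\varphi.\tag{15}$$

By Lemma 6 and Proposition 7(ii), $|\psi|\le C\varepsilon$ on $\operatorname{supp}\zeta$. Parts (i) and (ii) of the proposition then give
$$[\![\zeta^2\mathcal L\psi]\!]=[\![\psi\mathcal L^*(\zeta^2)]\!]\le C\varepsilon\Lambda,\qquad[\![\zeta^2|y|^2]\!]\le C\Lambda,\qquad[\![(1-\zeta^2)\operatorname{tr}K]\!]\le\Lambda.$$
Multiply (15) by $\zeta^2$, multiply Lemma 5 by $1-\zeta^2$, and add. We obtain
$$[\![\ell]\!]\le-\tfrac12\mathcal G+C\varepsilon\Lambda.\tag{16}$$

**The gain controls $v$.** Let $T_{ik}=e_iv_k-v_ie_k$, where the indices now denote components. Since $r$ is a gradient and $Dy=K-I$,
$$|v|^2=-\sum_{i,k}T_{ik}D_kq_i$$
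for each value of $\Gamma$. Multiply by $\mathbb P(\Gamma)\rho'\zeta^2$, integrate by parts in $x$, and sum over $\Gamma$:
$$[\![\zeta^2|v|^2]\!]=\sum_{i,k}[\![\big\langle\zeta q_i\,(\zeta T_{ik}y'_k+\zeta D_kT_{ik}+2T_{ik}D_k\zeta)\big\rangle]\!].$$
We have $|T|\le C|K-I|$, $|DT|\le C|DK|$ and $\langle|y'|^2\rangle\le\langle|Z|^2\rangle$. By Cauchy–Schwarz and Proposition 7(ii), the right side is at most $C(\mathcal G\Lambda)^{1/2}$. Consequently
$$\Big[\!\!\Big[\frac{|v|^2}{\operatorname{tr}K}\Big]\!\!\Big]\le\mathcal G+C(\mathcal G\Lambda)^{1/2}.\tag{17}$$

**Summation.** Restore the index $j$ and let $\mathcal G_*=\sum_j\mathcal G_j$. Proposition 7(iii), (14) and (17) give
$$\Lambda\le C\mathcal A\le C\mathcal G_*+C(\mathcal G_*\Lambda)^{1/2}.$$
Hence $\Lambda\le C\mathcal G_*$. By (16),
$$\sum_j[\![\ell_j]\!]\le\big(-\tfrac12+C\varepsilon\big)\mathcal G_*\le0$$
once $\varepsilon$ is small in terms of $d$. ∎

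## 6. The covering theorems

**Lemma 8.** *Let $S$ have $N\ge1$ points. Fix $M$ directions $e_j$, a number $\varepsilon>0$ and an integer $k\ge1$. At least one of the following holds.*

*(A) More than half of $S$ is covered by at most $M(k-1)$ $\varepsilon^{-1}$-graphs in these directions.*

*(B) There are a random point $X\in S$ and random $(\varepsilon,e_j)$-chains $\Gamma_j\subset S$ containing $X$ such that $H(X\mid\Gamma_j)\ge\log(k/2)$ for all $j$.*

*Proof.* For each direction $e=e_j$, order $S$ by declaring $z\preceq\tilde z$ if $|(\tilde z-z)^\perp|\le\varepsilon(\tilde z-z)_e$. Starting from $S$, remove disjoint chains of $k$ points for as long as possible. At most $N/k$ chains are removed.

The remainder $S_j$ has no chain of $k$ points. Grouping its points by the length of the longest chain ending at them splits it into at most $k-1$ antichains, as in Mirsky's theorem [14]. By Lipschitz extension, each antichain lies on an $\varepsilon^{-1}$-graph in direction $e_j$.

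Let $S_*=S\setminus\bigcup_jS_j$. If $\#S_*<N/2$, then (A) holds. Otherwise let $X$ be uniform on $S_*$, and let $\Gamma_j$ be the removed chain in direction $e_j$ that contains $X$. Then
$$H(X\mid\Gamma_j)=H(X)-H(\Gamma_j)\ge\log(N/2)-\log(N/k),$$
which is (B). ∎

### Proof of Theorem 1

Take $\varepsilon$ from Theorem 3 and let $L=1/\varepsilon$. In case (B), Theorem 3 gives $d\log(k/2)\le\log N$. So (A) holds for $k=\lfloor2N^{1/d}\rfloor+1$. Repeating this on the uncovered points, we cover $S$ by at most
$$2(d+1)\sum_{i\ge0}(2^{-i}N)^{1/d}=CN^{1/d}$$
graphs. This proves (a).

Next let $E$ be a finite union of closed dyadic cubes. Subdivide it into $N$ cubes of a common side $\delta$, and apply (a) to their centres. The slabs of width $(1+L)\sqrt d\,\delta$ around the resulting graphs cover $E$. Their total width is at most $C\delta N^{1/d}=C|E|^{1/d}$.

A general set with $|E|<m$ lies in an open set of measure less than $m$. Write this open set as the union of a sequence of nonoverlapping dyadic cubes. Cut the sequence into finite blocks $E_0,E_1,\dots$ with $|E_i|\le2^{-i}m$; a similar grouping is used in [8]. Covering each block and summing proves (b). ∎

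### Proof of Theorem 4

Put $\varepsilon=1/L$. Constants may now depend on $L$ and on the directions. The hypothesis says that
$$\max_j\big(|\xi\cdot e_j|-\varepsilon|\xi-(\xi\cdot e_j)e_j|\big)>0\qquad\text{for all }\xi\ne0.$$
By compactness, $|\xi|^2\le C\sum_j((e_j+b_j)\cdot\xi)^2$ whenever $b_j\perp e_j$ and $|b_j|\le\varepsilon$.

Let $X$ take values among the centres of the dyadic cubes of side $\delta$ in $[0,1]^d$. Let $\Gamma_j\ni X$ be $(\varepsilon,e_j)$-chains. By (5) and (6),
$$|y|^2\le C\sum_j\big(\langle|r_j|^2\rangle+|D\bar b_j|^2\big)\le C'\sum_j\langle|r_j|^2\rangle+C\sum_j\mathcal L\beta_j.\tag{18}$$
Since $Z$ is a standard Gaussian, $\mathbb E|y|^2=d-\mathbb E\operatorname{tr}K$. For the same reason, (8) gives
$$\mathbb E\langle|r_j|^2\rangle=1-\mathbb E\langle\operatorname{tr}K_j'\rangle-\mathbb E\mathcal L\varphi_j.$$

Take expectations in (18) and integrate against $dt/t$ over $[\delta^2,1]$. By (3) and Lemma 6, the terms containing $\mathcal L$ contribute $O(1)$.

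Restricting the integrals in (4) to $[\delta^2,1]$ also changes them by only $O(1)$. Indeed, $\operatorname{tr}K\le d/t$ for all $t$. For $t\le\delta^2$, estimating $X$ by the centre nearest to $Y$ gives
$$\mathbb E\operatorname{tr}K\le4\,\mathbb E\big[|Z|^2\,1_{|Z|\ge\delta/(2\sqrt t)}\big]\le Ct/\delta^2.$$
The same bounds hold conditionally on $\Gamma_j$. We conclude that
$$d\log\frac1\delta-H(X)\le C_0+C_1\sum_j\Big(\log\frac1\delta-H(X\mid\Gamma_j)\Big).\tag{19}$$

Apply Lemma 8 to a set of $N$ centres. In case (B), (19) gives $k\delta\le C(N\delta^d)^\alpha$ with $\alpha=1/(C_1M)$. So (A) holds for the least $k$ violating this bound. The three steps in the proof of Theorem 1 now apply with $\alpha$ in place of $1/d$, and give total width at most $Cm^\alpha$. A null set in $\mathbb R^d$ is handled by covering $\mathbb R^d$ with countably many open unit cubes.

For the converse, suppose that a hyperplane through the origin is not an $L$-graph in direction $e$. Then it contains a vector $e+b$ with $b\perp e$ and $L|b|<1$. Along lines in this direction, $z_e-f(z^\perp)$ increases at rate at least $1-L|b|$. Hence an $L$-slab of width $w$ in direction $e$ covers area at most $Cw$ of the unit disc in the hyperplane. If this holds for all $M$ directions, the total width of any cover is bounded below. ∎

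## 7. Proof of Theorem 2

Let $\varepsilon=\min(1,1/L)$. In this section chains are in coordinate directions and are *strict*: distinct points satisfy $|(z-\tilde z)^\perp|<\varepsilon|(z-\tilde z)_e|$. An $L$-graph meets a strict chain in the same direction at most once.

**Step 1: two twisted lattices.** We construct a finite set $S\subset\mathbb R^3$, with partitions into $n_j$ chains in direction $j$, such that
$$n_1n_2n_3<(\#S)^2.\tag{20}$$

Choose an integer $n$ such that $\theta=1/n$ satisfies $\theta(1+1/\varepsilon)<\varepsilon$. Put $\lambda=1+\theta^2$ and $P=n\lambda$. The planar lattices
$$G_\pm=\mathbb Z(1,\pm\theta)+\mathbb Z(\mp\theta,1)$$
have covolume $\lambda$ and contain $P\mathbb Z^2$. So each has $n^2+1$ points in every half-open cell of $P\mathbb Z^2$. For a large integer $k$, let $Q=[P,(k-1)P)^2$ and
$$S=\big((G_+\cap Q)\times\{0\}\big)\cup\big((G_-\cap Q)\times\{2P/\varepsilon\}\big).$$
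Then $\#S=2(k-2)^2(n^2+1)$. Matching the two layers within each cell partitions $S$ into $n_3=\#S/2$ chains in direction 3.

For direction 1, label a point of the layer $G_\pm$ by the integer $(\pm x_2-\theta x_1)/\lambda$, taken modulo $2kn$. Let $x,\tilde x$ have the same label, and put $\Delta=|x_1-\tilde x_1|$.

* If they are in the same layer, then $|x_2-\tilde x_2|=\operatorname{dist}(x_2-\tilde x_2,2kP\mathbb Z)\le\theta\Delta$.
* If they are in different layers, then
$$\theta\Delta\ge\operatorname{dist}(x_2+\tilde x_2,2kP\mathbb Z)\ge\max\big(2P,|x_2-\tilde x_2|\big).$$

In both cases $|x_2-\tilde x_2|+|x_3-\tilde x_3|\le\theta(1+1/\varepsilon)\Delta$. So each label class is a chain, and $n_1\le2kn$.

Interchanging $x_1$ and $x_2$ interchanges the two lattices, so likewise $n_2\le2kn$. Therefore
$$\frac{(\#S)^2}{n_1n_2n_3}\ge\Big(1-\frac2k\Big)^2\Big(1+\frac1{n^2}\Big),$$
which exceeds $1$ for large $k$. This proves (20).

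**Step 2: amplification.** Embed $S$ in $\mathbb R^d$, and use one-point chains in the directions $j>3$. Then $\prod_{j=1}^dn_j<(\#S)^{d-1}$.

Given two configurations $S$ and $\tilde S$, form $S+\delta\tilde S$. For small $\delta>0$, the sets $\Gamma+\delta\tilde\Gamma$ are strict chains whenever $\Gamma$ and $\tilde\Gamma$ are strict chains in the same direction. Under this product, both the numbers of points and the numbers of chains multiply.

Take the product of the $d$ copies of $S$ obtained by permuting the coordinates cyclically. It has $N_0=(\#S)^d$ points. In every coordinate direction it is partitioned into
$$\prod_jn_j=N_0^{1-1/d-\tau}$$
chains, for some $\tau>0$. Its powers are arbitrarily large sets $S_N$ of $N$ points, partitioned in each coordinate direction into $N^{1-1/d-\tau}$ chains. This proves the first assertion.

**Step 3: slabs.** Let $E=S_N+[0,\delta]^d$. For small $\delta$, the cubes are disjoint, and each $L$-graph in a coordinate direction meets at most $N^{1-1/d-\tau}$ of them. By Fubini's theorem, a slab of width $w$ covers at most $2wN^{1-1/d-\tau}\delta^{d-1}$ of the volume $|E|=N\delta^d$. Every cover of $E$ therefore has total width at least $\frac12N^\tau|E|^{1/d}$. Since $N$ is arbitrarily large, Theorem 1(b) fails for these directions. ∎
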